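\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cond}[thm]{Condition}
\def\Re{\mathop{\rm Re}}
\def\Spin{{\rm Spin}}
\def\SU{{\rm SU}}
\def\Diff{{\rm Diff}}
\def\Aut{{\rm Aut}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\CP{\mathbb{CP}}
\def\RP{\mathbb{RP}}
\def\d{{\rm d}}
\def\w{\wedge}
\def\ra{\rightarrow}
\def\ha{{\textstyle\frac12}}
\def\an#1{\langle#1\rangle}
\begin{document}
\title{A compact 8-manifold whose moduli space of holonomy Spin(7) metrics is disconnected}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{s1}

Two of the Riemannian holonomy groups allowed by Berger's theorem \cite{Ber}, $G_2$ and $\Spin(7)$, belong to no infinite family. Metrics with these holonomy groups were found locally by Bryant \cite{Bry}, and on complete manifolds by Bryant and Salamon \cite{BrSa}. Joyce constructed compact 8-manifolds with holonomy $\Spin(7)$, first from quotients of the torus \cite{Joy1} and then from Calabi--Yau 4-orbifolds with an antiholomorphic involution \cite{Joy2}. These constructions have been developed in \cite{Joy3,Cla,DoYo,Maj}, and Bazaikin \cite{Baz} has recently given a nonformal example.

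Joyce also described the deformations of such a metric: they are unobstructed, and locally they are determined by the cohomology class of the parallel 4-form. This leaves a basic global question. {\it Does a compact $8$-manifold determine its holonomy $\Spin(7)$ metric, up to deformation and diffeomorphism?} If so, classifying compact manifolds with holonomy $\Spin(7)$ would amount to listing the underlying smooth manifolds.

For $G_2$ the answer is no, by work of Crowley, Goette and Nordstr\"om \cite{CGN}. They use $\eta$-invariants to refine a homotopy invariant of $G_2$-structures \cite{CrNo}. These are odd-dimensional tools, and a compact 8-manifold with holonomy $\Spin(7)$ carries only two homotopy classes of $\Spin(7)$-structures compatible with its orientation \cite{Alv}. As far as we know the question for $\Spin(7)$ has remained open. We shall answer it.

\begin{thm}
\label{main}
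There is a compact, simply-connected $8$-manifold $M$ such that the space of metrics on $M$ with holonomy $\Spin(7)$, modulo all diffeomorphisms of $M$, has at least $17$ connected components.
\end{thm}

As we divide by the whole diffeomorphism group, these components are not translates of one another by mapping classes. The same conclusion holds for the moduli space of all Ricci-flat metrics on $M$, and at least nine of the components are represented by mutually homotopic $\Spin(7)$-structures (Corollary \ref{cor}).

The proof has four steps.

\begin{itemize}
\item[(a)] We show that an isometry which acts trivially on $H^4_-(M)$ survives every deformation of the metric. The Lefschetz numbers of such isometries are therefore invariants of a component of the moduli space.

\item[(b)] We write down Calabi--Yau 4-orbifolds $Y_\lambda$, for all but finitely many $\lambda\in\R$, with an antiholomorphic involution $\sigma$ to which the construction of \cite{Joy2} applies. They also have a holomorphic involution $\gamma$ acting trivially on $H^{1,1}$ and $H^{3,1}$.

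\item[(c)] We resolve $Y_\lambda/\an\sigma$ to get a manifold $M_\lambda$ with holonomy $\Spin(7)$ whose isometry group is $\{1,\gamma\}$, where $\gamma$ acts trivially on $H^4_-(M_\lambda)$.

\item[(d)] At each excluded value of $\lambda$ the 4-fold has two nodes, which are exchanged by $\sigma$ and fixed by $\gamma\sigma$. Because $\sigma$ exchanges them, the diffeomorphism type of $M_\lambda$ is the same on both sides. Because $\gamma\sigma$ fixes them, the fixed set of $\gamma$ in $M_\lambda$ undergoes a surgery, and the Lefschetz number jumps.
\end{itemize}

The principle behind (a) is familiar in complex geometry; see Szendr\H oi \cite{Sze} for Calabi--Yau 3-folds and Hassett and Tschinkel \cite{HaTs} for hyperk\"ahler manifolds. Manetti \cite{Man} used finite group actions which are stable under deformation to separate deformation classes of diffeomorphic algebraic surfaces. The 4-folds in (b) are birational to quotients of fibre products over $\CP^1$, in the spirit of Schoen \cite{Sch}. All the nonlinear analysis we need is due to Joyce.

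Section \ref{s2} recalls Joyce's results, and \S\ref{s3} defines the invariant. In \S\ref{s4} we carry out his construction in the presence of an involution. The orbifolds $Y_\lambda$ are built in \S\ref{s5} and their symmetries are studied in \S\ref{s6}. Section \ref{s7} compares different values of $\lambda$ and proves Theorem \ref{main}, and \S\ref{s8} has some closing remarks.

\section{Background on holonomy $\Spin(7)$}
\label{s2}

We follow the conventions of \cite{Joy2,Joy3}. A $\Spin(7)$-structure on an 8-manifold is a 4-form $\Omega$ pointwise equivalent to the form
\[
\Omega_0=\ha\omega_0\w\omega_0+\Re(\theta_0)
\]
on $\C^4$, where $\omega_0$ and $\theta_0$ are the standard K\"ahler form and complex volume form. It determines a metric $g$ and an orientation, which for $\Omega_0$ is the complex one. It is {\it torsion-free} if $\d\Omega=0$. Cohomology has real coefficients unless we say otherwise, and $L(\phi,X)$ is the Lefschetz number of a map $\phi:X\ra X$.

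\subsection{The moduli space}

Let $M$ be a compact 8-manifold admitting a metric with holonomy $\Spin(7)$. By \cite[Th.~C]{Joy1} and \cite[\S10.6]{Joy3}, $M$ is simply-connected and spin with $\hat A(M)=1$, and all torsion-free $\Spin(7)$-structures on $M$ have holonomy $\Spin(7)$ and induce the same orientation. Every diffeomorphism preserves this orientation, as $\hat A(M)\ne0$.

Write $\mathcal X$ for the set of torsion-free $\Spin(7)$-structures on $M$, with the $C^\infty$ topology. A metric with holonomy $\Spin(7)$ is induced by exactly one $\Omega\in\mathcal X$, and this identifies $\mathcal X$ with the space of such metrics. So the space in Theorem \ref{main} is $\mathcal X/\Diff(M)$, and the group $\Aut(\Omega)$ of diffeomorphisms preserving $\Omega$ is the isometry group of $g$. This group is finite, since $g$ is Ricci-flat and $b^1(M)=0$. We write $H^4(M)=H^4_+\oplus H^4_-$ for the splitting into self-dual and anti-self-dual harmonic forms, which depends on $g$.

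\begin{thm}[{\cite[Th.~D]{Joy1}, \cite[Th.~10.7.1]{Joy3}}]
\label{torelli}
Let $\Diff_0(M)$ be the group of diffeomorphisms isotopic to the identity. Then $\mathcal T=\mathcal X/\Diff_0(M)$ is a smooth manifold of dimension $1+b^4_-(M)$. The map $\mathcal T\ra H^4(M)$ induced by $\Omega\mapsto[\Omega]$ is an immersion, and its derivative at $\Omega$ has image $\R[\Omega]\oplus H^4_-$.
\end{thm}

\subsection{Joyce's construction from Calabi--Yau 4-orbifolds}
\label{s22}

We summarize \cite[\S4--\S5]{Joy2} in the case of one singular point. Define maps $\alpha,\beta$ of $\R^8=\C^4$ by
\[
\alpha(z)=iz,\qquad \beta(z_1,z_2,z_3,z_4)=(\bar z_2,-\bar z_1,\bar z_4,-\bar z_3).
\]
They preserve $\Omega_0$ and generate a quaternion group $G$ of order 8. The blow-up of $\C^4/\an\alpha$ at 0 carries Calabi's Ricci-flat K\"ahler metric, whose potential is a function of the radius, and hence a torsion-free $\Spin(7)$-structure. Its quotient by the free involution $\beta$ is a $\Spin(7)$-manifold $X_1$ asymptotic to $\R^8/G$. There is a second set of complex coordinates on $\R^8$ in which $\Omega_0=\ha\omega_0'\w\omega_0'+\Re(\theta_0')$ is again standard, but the formulae for $\alpha$ and $\beta$ are exchanged. Using these, we blow up $\C^4/\an\beta$ and divide by $\alpha$ to get a second $\Spin(7)$-manifold $X_2$ asymptotic to $\R^8/G$.

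\begin{cond}
\label{cond1}
$Y$ is a compact complex 4-orbifold with $c_1(Y)=0$ and $h^{2,0}(Y)=0$, which admits K\"ahler metrics. It has one singular point $p$, modelled on $\C^4/\an\alpha$, and $Y\setminus\{p\}$ is simply-connected. The map $\sigma:Y\ra Y$ is an antiholomorphic involution whose only fixed point is $p$.
\end{cond}

Assume this, and choose a K\"ahler class $\kappa$ with $\sigma^*\kappa=-\kappa$. Let $\omega$ be the Ricci-flat K\"ahler form in $\kappa$; its metric has holonomy $\SU(4)$. There is a normalized holomorphic volume form $\theta$ with $\sigma^*\theta=\bar\theta$, unique up to sign. Then $\ha\omega\w\omega+\Re(\theta)$ descends to a torsion-free $\Spin(7)$-structure $\Omega_Z$ on $Z=Y/\an\sigma$. By \cite[Prop.~5.3]{Joy2} we can identify $T_pY$ with $\C^4/\an\alpha$ so that $\omega,\theta,\d\sigma$ become $\omega_0,\theta_0,\beta$.

Let $M$ be the manifold made by gluing $X_2$, scaled by a small factor $t$, into $Z$ at $p$ using the exponential map, and let $\pi^t:M\ra Z$ be the projection. On an annulus of radius comparable to $t^{4/5}$, each of the two 4-forms is $\Omega_0$ plus an exact form. Joining the primitives with a radial cut-off gives a closed 4-form $\xi^t$ on $M$. Put $\Omega^t=\Theta(\xi^t)$ and $\phi^t=\xi^t-\Omega^t$, where $\Theta$ is the natural pointwise projection to $\Spin(7)$-structures. Then $\Omega^t=\Omega_Z$ outside a region of diameter $O(t^{4/5})$.

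\begin{thm}[{\cite[Th.~2.6 and \S5]{Joy2}}]
\label{joyce}
The manifold $M$ is simply-connected. For small $t$ it has a torsion-free $\Spin(7)$-structure $\tilde\Omega^t$ with holonomy $\Spin(7)$, such that $\Vert\tilde\Omega^t-\Omega^t\Vert_{C^0}=O(t^{1/2})$.
\end{thm}

We also need to recall how $\tilde\Omega^t$ is obtained, in \cite[Th.~A]{Joy1} and \cite[\S13.7]{Joy3}. It is $\Theta(\Omega^t+\eta)$, where $\eta$ is the limit of anti-self-dual 4-forms $\eta_j$, $L^2$-orthogonal to the harmonic forms, with
\[
\eta_0=0\quad\text{and}\quad \d\eta_j=\d\phi^t+\d F(\eta_{j-1}).
\]
Here $F$ is a pointwise nonlinear map determined by $\Omega^t$. A closed anti-self-dual form is harmonic, so these conditions determine each $\eta_j$ uniquely. Therefore {\it any diffeomorphism preserving $\Omega^t$ and $\phi^t$ preserves $\tilde\Omega^t$}.

\begin{lem}
\label{smoothtype}
Suppose $(Y,\sigma)$ and $(Y',\sigma')$ satisfy Condition \ref{cond1} and are diffeomorphic as orbifolds with involution. Then for any $\kappa,\theta$ and $\kappa'$ we can choose the sign of $\theta'$ so that the resulting manifolds $M$ and $M'$ are diffeomorphic.
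\end{lem}

\begin{proof}
The orbifold group $G$ has three subgroups of order 4, namely $\an\alpha$, $\an\beta$ and $\an{\alpha\beta}$. As a smooth resolution of $\R^8/G$, the manifold $X_2$ is determined by $\an\beta$: we use a generator as a complex structure, blow up $\R^8/\an\beta$, and divide by $G/\an\beta$. An orbifold diffeomorphism can be isotoped to be linear near $p$. So $M$ depends up to diffeomorphism only on the smooth orbifold $Z$ and the subgroup $\an\beta$.

Multiplying the coordinates on $T_pY$ by $e^{i\pi/4}$ changes the sign of $\theta_0$ and replaces $\beta$ by $\alpha^{-1}\beta$. Thus the two signs of $\theta$ select the two subgroups other than $\an\alpha$. The given diffeomorphism $Z\ra Z'$ respects $\an\alpha$, so for one sign of $\theta'$ it respects $\an\beta$.
\end{proof}

\section{A deformation invariant}
\label{s3}

Let $M$ be any compact 8-manifold admitting metrics with holonomy $\Spin(7)$.

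\begin{dfn}
Let $\Omega\in\mathcal X$. Call $\gamma\in\Aut(\Omega)$ {\it persistent} if it acts trivially on $H^4_-$. Let $\mathcal P(\Omega)$ be the finite group of automorphisms of $H^*(M)$ induced by persistent elements, and define
\[
\Lambda(\Omega)=\bigl\{L(\gamma,M):\gamma\in\Aut(\Omega)\text{ is persistent}\bigr\}\subset\Z.
\]
\end{dfn}

An isometry preserves $H^4_+$ and $H^4_-$. Hence $\gamma\in\Aut(\Omega)$ is persistent if and only if
\begin{equation}
\label{definite}
\text{the intersection form is positive definite on }(\gamma^*-1)H^4(M).
\end{equation}
This criterion does not involve the metric.

\begin{thm}
\label{invariant}
The group $\mathcal P(\Omega)$ is a locally constant function of $\Omega\in\mathcal X$. Consequently $\Lambda$ descends to a locally constant function on $\mathcal X/\Diff(M)$.
\end{thm}

\begin{proof}
Fix $\Omega$, with metric $g$. Let $\Pi:\mathcal T\ra\R[\Omega]\oplus H^4_-$ be the map of Theorem \ref{torelli} followed by orthogonal projection in the $L^2$ inner product of $g$. Then $\Pi$ is injective on a neighbourhood $\mathcal U$ of the class of $\Omega$.

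Let $\gamma\in\Aut(\Omega)$ be persistent. It acts on $\mathcal T$ by pull-back, fixing the class of $\Omega$. On $H^4(M)$ it acts orthogonally and fixes $\R[\Omega]\oplus H^4_-$ pointwise, so $\Pi\circ\gamma=\Pi$. Therefore $\gamma$ is the identity on $\mathcal U\cap\gamma^{-1}(\mathcal U)$. This says that every $\Omega'\in\mathcal X$ near $\Omega$ has an automorphism isotopic to $\gamma$, which is persistent by \eqref{definite}. As $\Aut(\Omega)$ is finite, $\mathcal P(\Omega)\subseteq\mathcal P(\Omega')$ for all $\Omega'$ near $\Omega$.

For the reverse inclusion, suppose that $\Omega_n\ra\Omega$, and that $\gamma_n\in\Aut(\Omega_n)$ are persistent with $\gamma_n^*\notin\mathcal P(\Omega)$. By the Arzel\`a--Ascoli and Myers--Steenrod theorems, a subsequence of the $\gamma_n$ converges uniformly to an isometry $\gamma$ of $g$. Far along this subsequence $\gamma_n$ is homotopic to $\gamma$, so $\gamma_n^*=\gamma^*$. Then $\gamma$ is persistent by \eqref{definite}, a contradiction.

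Finally, $\Lambda(\Omega)$ is determined by $\mathcal P(\Omega)$, and is unchanged by diffeomorphisms since Lefschetz numbers are invariant under conjugation.
\end{proof}

\section{Resolving orbifolds with an involution}
\label{s4}

We now compute $\Lambda$ for certain of the metrics in Theorem \ref{joyce}. Let $Y,\sigma,\kappa,\theta$ be as in \S\ref{s22}. Write $\hat Y$ for the blow-up of $Y$ at $p$, a compact K\"ahler manifold, and $E\cong\CP^3$ for the exceptional divisor. Then $\sigma$ lifts to a free involution of $\hat Y$.

\begin{cond}
\label{cond2}
$\gamma$ is a holomorphic involution of $Y$ which commutes with $\sigma$ and preserves $\kappa$ and $\theta$. Moreover
\begin{itemize}
\item[(i)] the fixed set of $\gamma$ in $E$ is a pair of lines;
\item[(ii)] $\gamma$ acts trivially on $H^2(\hat Y)$ and $H^{3,1}(\hat Y)$; and
\item[(iii)] $1$ and $\gamma$ are the only holomorphic automorphisms of $Y$ which commute with $\sigma$ and preserve $\kappa$ and $\theta$.
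\end{itemize}
\end{cond}

We assume this for the rest of the section. It does not depend on the sign of $\theta$.

\begin{prop}
\label{lift}
The involution $\gamma$ of $Z$ lifts to an involution of $M$ which is a persistent automorphism of $\tilde\Omega^t$, and
\begin{equation}
\label{lefschetz}
L(\gamma,M)=\ha\bigl(L(\gamma,\hat Y)+L(\gamma\sigma,\hat Y)\bigr).
\end{equation}
\end{prop}

\begin{proof}
By uniqueness of the Ricci-flat metric in $\kappa$, the map $\gamma$ preserves $\omega$, and so $\Omega_Z$. Its derivative at $p$ is represented by $A\in\SU(4)$, defined up to a power of $i$. By (i) the eigenvalues of $A$ are $\mu,\mu,-\mu,-\mu$. Then $\mu^4=1$, so we can take $A^2=1$. Since $\gamma$ commutes with $\sigma$ we have $\beta A\beta^{-1}=i^kA$ for some $k$. Squaring shows that $i^k=\pm1$, and so $A\beta=\pm\beta A$.

Thus in the second set of complex coordinates $A$ is a linear or antilinear isometry. It preserves $\Omega_0$ and $\omega_0'\w\omega_0'$, and hence $\Re(\theta_0')$. So it lifts to the blow-up of $\C^4/\an\beta$, preserving Calabi's metric and the $\Spin(7)$-structure. As $A$ commutes with $\alpha$, it descends to $X_2$. The exponential map is equivariant, so $\gamma$ lifts to $M$. Averaging the two primitives used to define $\xi^t$ makes them $\gamma$-invariant without affecting their estimates, and we always make this choice. Then $\gamma$ preserves $\Omega^t$ and $\phi^t$, and therefore $\tilde\Omega^t$.

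Next compare $M$ with $\hat Y/\an\sigma$, which is the resolution of $Z$ using $X_1$. Each $X_n$ retracts onto the quotient of $\CP^3$ by a free antiholomorphic involution. So $H^*(X_n)$ is $\R$ in degrees 0 and 4 and zero otherwise. The action of $\gamma$ on it is trivial, being induced by a holomorphic or antiholomorphic automorphism of $\CP^3$. Since $S^7/G$ is a rational homology sphere, for $0<k<8$ there are equivariant splittings
\[
H^k(M)=H^k(Z)\oplus H^k(X_2),\qquad H^k(\hat Y/\an\sigma)=H^k(Z)\oplus H^k(X_1).
\]
Hence $L(\gamma,M)=L(\gamma,\hat Y/\an\sigma)$, which gives \eqref{lefschetz}.

The splittings also identify the $(-1)$-eigenspace of $\gamma$ on $H^4(M)$ with a subspace of its $(-1)$-eigenspace on $H^4(\hat Y)$, multiplying the intersection form by 2. A class in the latter has type $(2,2)$, by (ii) and $\gamma^*\theta=\theta$. It is primitive, because $\gamma$ acts trivially on $H^2(\hat Y)$ and so on $H^6(\hat Y)$. By the Hodge--Riemann relations the intersection form is positive definite on real primitive $(2,2)$-classes. Thus \eqref{definite} holds.
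\end{proof}

\begin{prop}
\label{isom}
If $t$ is small then $\Aut(\tilde\Omega^t)=\{1,\gamma\}$.
\end{prop}

\begin{proof}
Take any sequence $t_n\ra0$ and put $\Gamma_n=\Aut(\tilde\Omega^{t_n})$. The maps $\pi^{t_n}:M\ra Z$ change distances by an amount tending to zero, and $\tilde\Omega^{t_n}\ra\Omega_Z$ uniformly on compact subsets of $Z_0=Z\setminus\{p\}$.

Let $\varphi_n\in\Gamma_n$. By the Arzel\`a--Ascoli argument, after passing to a subsequence there is a distance-preserving bijection $\varphi$ of $Z$ such that the distance between $\pi^{t_n}\circ\varphi_n$ and $\varphi\circ\pi^{t_n}$ tends uniformly to zero. It fixes $p$, the only point where $Z$ is not a topological manifold, and it is a smooth isometry of $Z_0$.

On compact subsets of $Z_0$ the derivatives of the $\varphi_n$ are bounded, and $\varphi_n^*\Omega_Z\ra\Omega_Z$ uniformly. On the other hand $\Omega_Z$ is closed, so the homotopy from $\varphi$ to $\varphi_n$ along short geodesics gives $\varphi_n^*\Omega_Z-\varphi^*\Omega_Z=\d\zeta_n$, with $\zeta_n\ra0$ uniformly on compact sets. Taking limits as currents, $\varphi^*\Omega_Z=\Omega_Z$.

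Now $\varphi$ lifts to an isometry of the universal cover $Y\setminus\{p\}$ of $Z_0$, commuting with $\sigma$. The holonomy is $\SU(4)$, so the lift is holomorphic or antiholomorphic, and composing with $\sigma$ if necessary we make it holomorphic. It then preserves $\omega$ and $\Re(\theta)$, and so $\theta$, and it extends over $p$. By (iii), $\varphi$ is $1$ or $\gamma$.

It follows that there are $\epsilon_n\ra0$ such that every element of $\Gamma_n$ is uniformly within $\epsilon_n$ of $1$ or of $\gamma$. For large $n$ those close to $1$ form a subgroup $\Gamma_n^0$ of index 2. We show that it is trivial by a degree argument, as in Newman's theorem \cite{New}.

Take a coordinate chart in $Z_0$ containing concentric balls $\mathbb B_1\subset\mathbb B_2\subset\mathbb B_3$ of radii $1,2,3$. For large $n$, elements of $\Gamma^0_n$ move points of $\mathbb B_2$ by less than $\frac14$. Define $m:\mathbb B_2\ra\R^8$ by letting $m(x)$ be the mean of the points $\varphi(x)$ for $\varphi\in\Gamma_n^0$. Then $m$ is within $\frac14$ of the inclusion, so it has degree 1 over $\mathbb B_1$. The points with nontrivial stabilizer have measure zero. So there is a regular value $y\in\mathbb B_1$ for which $m^{-1}(y)$ is a union of free $\Gamma^0_n$-orbits. As $\Gamma_n^0$ preserves orientation, the sign of $\det(\d m)$ is constant on each orbit. Hence $\vert\Gamma_n^0\vert$ divides 1.
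\end{proof}

Combining the two propositions gives:

\begin{thm}
\label{compute}
If Conditions \ref{cond1} and \ref{cond2} hold, then $M$ has a torsion-free $\Spin(7)$-structure $\Omega$ with holonomy $\Spin(7)$ and
\[
\Lambda(\Omega)=\bigl\{\chi(M),\ \ha\bigl(L(\gamma,\hat Y)+L(\gamma\sigma,\hat Y)\bigr)\bigr\}.
\]
\end{thm}

\section{A family of Calabi--Yau 4-orbifolds}
\label{s5}

Our 4-folds are made from a pencil of quartic surfaces and a pencil of genus one curves, each with an involution and a real structure.

\subsection{A pencil of quartic surfaces}

On $\C^4$ define
\[
Q(z)=z_0^2+z_1^2+z_2^2+z_3^2,\qquad \iota(z_0,z_1,z_2,z_3)=(-z_1,z_0,-z_3,z_2).
\]
Let $R\subset\CP^3$ be the quadric $Q=0$. As $\iota^2=-1$, it induces an involution of $\CP^3$. Its fixed set is a pair of lines $\ell_1,\ell_2$ contained in $R$.

\begin{lem}
\label{quartic}
There is a real quartic form $q$ with $q\circ\iota=q$ for which the function $f=q/Q^2$ on $\CP^3\setminus R$ has the following properties.
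\begin{itemize}
\item[{\rm(i)}] $\d q$ and $\d Q$ are independent along the curve $C=\{q=Q=0\}$.
\item[{\rm(ii)}] $f$ has exactly $40$ critical points, all real and nondegenerate. They form $20$ orbits of $\iota$, with distinct critical values $c_1<\cdots<c_{20}$. Those with values $c_5,\ldots,c_{12}$ have Morse index $1$ on $\RP^3$.
\item[{\rm(iii)}] If a projective transformation $A$ preserves $R$, and $f\circ A$ is an affine function of $f$, then $A$ is $1$ or $\iota$.
\end{itemize}
\end{lem}

\begin{proof}
Consider the equation $\d q\w\d Q=0$. Its solutions off $R$ are the critical points of $f$, and (i) holds if there are none on $R$. For $q_0=\sum z_j^4$ the solutions are the 40 points of $\CP^3$ with all coordinates in $\{0,\pm1\}$, and none lies on $R$. At a point with $k$ nonzero coordinates we have $f=1/k$, and the Hessian of $q_0$ on the unit sphere has eigenvalues $8/k$ and $-4/k$, with multiplicities $k-1$ and $4-k$. So there are $8,16,12,4$ nondegenerate critical points with values $\frac14,\frac13,\frac12,1$ and indices $0,1,2,3$ respectively.

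For a real invariant $q$ close to $q_0$ there is one solution near each of these, which is real and nondegenerate, and by compactness there are no others. If a real unit vector $z'$ represents a critical point, then adding a small multiple of $(z\cdot z')^4+(z\cdot\iota z')^4$ to $q$ changes the critical value at $[z']$ and $[\iota z']$ at rate 1, and all others at a strictly smaller rate. So we can make the 20 values distinct, giving (i) and (ii).

For (iii), the affine function must permute the $c_k$. It is therefore the identity or the reflection exchanging $c_1$ and $c_{20}$. The reflection would take a value near $\frac12$ to one near $\frac34$, which is impossible. So $f\circ A=f$, and $A$ preserves each of the 20 orbits. Hence one of $A$ and $\iota A$ fixes at least 20 critical points.

The fixed set of a nontrivial projective transformation lies in the union of a plane and a point, or of two lines. A $d$-dimensional subspace of $\C^4$ projects injectively to some $d$ coordinates, so it contains at most $3^d$ vectors of $\{0,\pm1\}^4$. Thus for $q_0$ a plane contains at most 13 critical points and a line at most 4, and this stays true for $q$ close to $q_0$. So a nontrivial transformation fixes at most 14 of them, and $A$ or $\iota A$ is the identity.
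\end{proof}

\subsection{A pencil of genus one curves}

Let $S=\CP^1\times\CP^1$, with affine coordinates $x=x_1/x_0$ and $y=y_1/y_0$. Define sections of $\mathcal O(2,2)$ by
\[
a=x_0x_1y_0y_1,\qquad b=(1-i)(x_0^2y_0^2+x_1^2y_1^2)+(1+i)(x_1^2y_0^2+x_0^2y_1^2).
\]
The curve $D=\{a=0\}$ is a cycle of four lines $D_1,\ldots,D_4$, meeting at four {\it corners}. The curve $b=0$ meets $D$ transversely in eight {\it base points}, none of which is a corner. One of them is $o=(0,e^{i\pi/4})$.

Let $\tau$ change the signs of $x_1$ and $y_1$, and let $\rho$ conjugate all the coordinates and exchange $y_0$ and $y_1$, so that
\[
\tau(x,y)=(-x,-y),\qquad \rho(x,y)=(\bar x,1/\bar y).
\]
These are commuting involutions of $S$. The first preserves $a$ and $b$, and the second conjugates them. The fixed points of $\tau$ are the corners, $\rho$ fixes $o$, and $\tau\rho$ has no fixed points.

On $S\setminus D$ put
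\[
e=\frac ba=(1-i)\Bigl(xy+\frac1{xy}\Bigr)+(1+i)\Bigl(\frac xy+\frac yx\Bigr).
\]
Using $xy$ and $x/y$ as local coordinates, we see that $e$ has eight critical points, all nondegenerate. They are $\pm(1,1)$ with value $4$, $\pm(1,-1)$ with value $-4$, and the four points $(\pm i,\pm i)$ with values $\pm4i$. On the fixed set of $\rho$, where $x$ is real and $y=\exp(i\vartheta)$, we have
\[
e=2(x+x^{-1})\cos\vartheta+2(x-x^{-1})\sin\vartheta.
\]
The four critical points with values $\pm4$ lie on this real surface, and each has Morse index 1 there.

For $s\in\C$ let $B_s\subset S$ be the curve $b=sa$. If $s\notin\{\pm4,\pm4i\}$ it is a smooth curve of genus one, on which $\tau$ acts freely, and so by a translation. Otherwise it is a connected singular curve, all of whose components are rational.

\subsection{The 4-folds $W_\lambda$ and their resolutions}

Fix $\epsilon>0$ with $8\epsilon<c_{k+1}-c_k$ for all $k$. On $U=(\CP^3\setminus R)\times(S\setminus D)$ define
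\[
\Phi=f-\epsilon e.
\]
Its set of critical values is $\Delta=\{c_k\pm4\epsilon,\ c_k\pm4i\epsilon:1\le k\le20\}$. We shall compactify the level sets of $\Phi$.

\begin{dfn}
Let $P$ be the $\CP^1$-bundle over $\CP^3\times S$ with homogeneous fibre coordinates $[u,v]$, where $u/v$ takes values in $\mathcal O(4,-2,-2)$. For $\lambda\in\C$ define $W_\lambda\subset P$ by
\begin{equation}
\label{W}
ua=vQ^2,\qquad u(\epsilon b+\lambda a)=vq.
\end{equation}
Let $\iota$ and $\tau$ act on $W_\lambda$ through $\CP^3$ and $S$ respectively, fixing $u$ and $v$. When $\lambda$ is real, extend $\rho$ to $W_\lambda$ by conjugating $z$, $u$ and $v$. These involutions commute. Put
\[
\delta=\iota\tau,\qquad\sigma=\iota\rho.
\]
\end{dfn}

The part of $W_\lambda$ over $U$ is $\{\Phi=\lambda\}$. The fibre of $W_\lambda$ over $z\in\CP^3\setminus R$ is $B_s$, where $f(z)=\lambda+\epsilon s$.

\begin{prop}
\label{resolve}
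Let $\lambda\notin\Delta$. Then $W_\lambda$ has a connected projective resolution $\tilde W_\lambda$, to which the involutions lift, and which is an isomorphism over $\CP^3\setminus R$. It has the following properties.
\begin{itemize}
\item[{\rm(i)}] $\tilde W_\lambda$ has a holomorphic volume form preserved by $\iota$ and $\tau$.
\item[{\rm(ii)}] The set $v=0$ is a disjoint union of eight copies $E_{o'}$ of $\CP^3$, one for each base point $o'$. Near each, $\tilde W_\lambda$ is isomorphic to a neighbourhood of the zero section in $\mathcal O(-4)$.
\item[{\rm(iii)}] Each irreducible divisor of $\tilde W_\lambda$ lying over $R$ is preserved by $\iota$, and its smooth models have $h^{2,0}=0$.
\item[{\rm(iv)}] The fixed set of $\delta$ is a disjoint union of eight smooth rational surfaces, one over each line $\ell_j\times\{\text{corner}\}$. Each is preserved by $\iota$.
\end{itemize}
\end{prop}

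\begin{proof}
Where $v=0$ we may put $u=1$, and \eqref{W} gives $a=b=0$. Near a base point, $a$ and $\epsilon b+\lambda a$ are coordinates on $S$, and \eqref{W} expresses them as functions of $(z,v)$. So $W_\lambda$ is smooth there, and has the form given in (ii).

Elsewhere put $v=1$. If $Q\ne0$ then $a\ne0$, so we are on the smooth hypersurface $\Phi=\lambda$. Suppose $Q=0$. If $q\ne0$, the second equation of \eqref{W} determines $u$ as a nonvanishing function on $\CP^3\times S$. If $q=0$, then $Q$ and $q$ are part of a coordinate system on $\CP^3$, and we use the second equation to eliminate $q$, keeping $u$ as a coordinate. In both cases $W_\lambda$ is the hypersurface $Q^2=ua$ in a smooth 5-fold. So its singularities have the local forms
\begin{equation}
\label{models}
r^2=xy,\qquad r^2=ux,\qquad r^2=uxy
\end{equation}
in $\C^5$, where $r$ stands for $Q$, and $x,y$ are local equations of components of $D$. The singular set is the union of $R\times\{\text{corners}\}$ and $C\times D\times\{u=0\}$.

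Blow up $R\times\{\text{corners}\}$, which is locally $r=x=y=0$. This resolves the first model. It replaces the third by one smooth chart and two charts of the second kind. What remains is a smooth surface of transverse $A_1$ singularities, consisting of the proper transforms of the four surfaces $C\times D_j$. Blow this up to get $\tilde W_\lambda$. Both centres are preserved by the involutions. Each has codimension 3 in the local ambient space, and the hypersurface has multiplicity 2 along it, so both blow-ups are crepant. The part of $\tilde W_\lambda$ over $\CP^3\setminus R$ is dense and has connected fibres, so $\tilde W_\lambda$ is connected.

The product of the two equations \eqref{W} is a section of $K_P^{-1}$, so the residue construction trivializes the canonical sheaf of $W_\lambda$. Both $\iota$ and $\tau$ preserve the equations and act on the homogeneous coordinates with determinant 1. This proves (i).

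The divisors of $W_\lambda$ over $R$ are $C\times S\times\{u=0\}$, and four divisors birational to $R\times D_j$. The blow-ups add four conic bundles over $R$, and four conic bundles over surfaces birational to $C\times D_j$. Each of these is irreducible and $\iota$-invariant, and a smooth model has no holomorphic 2-forms. This proves (iii).

The fixed set of $\delta$ in $\CP^3\times S$ consists of the eight lines $\ell_j\times\{\text{corner}\}$. Near a point of one of them, $W_\lambda$ is the hypersurface $r^2=uxy$ in $\CP^3\times S$, with $u=q/(\epsilon b+\lambda a)$. Trivialize $\mathcal O(1)$ on $\CP^3$ by a linear form on which $\iota$ acts by $\pm i$. Then $r,x,y$ are odd under $\delta$, and $u$ is even. Complete $r,x,y$ to a coordinate system with an odd function $w$ and an even function $w'$. If $u$ vanishes at the point we can take $w'=u$, and otherwise we absorb $u$ into $x$. So the equation is $r^2=cxy$, with $c=w'$ or $c=1$.

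After the first blow-up this is an open set in the total space of the bundle $\mathcal O(-1)\oplus\mathcal O$ over the surface
\[
\bigl\{([r,x,y],w')\in\CP^2\times\C:r^2=cxy\bigr\},
\]
and $\delta$ acts as $-1$ on the fibres. The second blow-up replaces this surface by its minimal resolution. So the fixed set over each line is a smooth surface mapping onto the line, with connected fibres and general fibre $\CP^1$. This proves (iv).
\end{proof}

The assumption $\lambda\notin\Delta$ was used only for smoothness over $U$, and all the local coordinates above can be chosen to depend holomorphically on $\lambda$. So the same blow-ups define $\tilde W_\lambda$ for every $\lambda\in\C$. These form a proper family over $\C$ which is smooth except at the critical points of $\Phi$, and the fixed sets of $\delta$ form a smooth family.

\subsection{The orbifolds $Y_\lambda$}

\begin{dfn}
Let $\lambda\notin\Delta$. Blow up $\tilde W_\lambda$ along the fixed set of $\delta$ and divide by $\delta$. By Proposition \ref{resolve}(i) and (iv), the result $\hat Y_\lambda$ is a smooth projective 4-fold with trivial canonical bundle. The divisors $E_o$ and $E_{\tau o}$ are exchanged by $\delta$. Let $E\cong\CP^3$ be their image in $\hat Y_\lambda$. As $\mathcal O(-4)$ is the blow-up of $\C^4/\an\alpha$ at 0, we can contract $E$ to a point $p$, giving a complex orbifold $Y_\lambda$.

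Write $\gamma$ for the involution of $\hat Y_\lambda$ or $Y_\lambda$ induced by $\iota$. When $\lambda$ is real, $\rho$ and $\sigma$ preserve $E_o$, so they also act on $\hat Y_\lambda$ and $Y_\lambda$, and $\rho=\gamma\sigma$.
\end{dfn}

\begin{prop}
\label{Ycond}
For $\lambda\in\R\setminus\Delta$, the pair $(Y_\lambda,\sigma)$ satisfies Condition \ref{cond1}.
\end{prop}

\begin{proof}
A fixed point of $\sigma$ in $\hat Y_\lambda$ would give a point of $\CP^3\times S$ fixed by $\sigma$ or by $\delta\sigma=\tau\rho$. But $\sigma$ acts on $\CP^3$ by $z\mapsto\iota\bar z$, which has no fixed points, and $\tau\rho$ has none on $S$. So $\sigma$ is free on $\hat Y_\lambda$, and fixes only $p$ in $Y_\lambda$.

Let $H$ be an ample divisor on $\hat Y_\lambda$, with $H\vert_E=\mathcal O(k)$. Then $4H+kE$ is nef and big, and has degree zero exactly on the curves in $E$. As the canonical bundle is trivial, a multiple of it is free by the base-point-free theorem \cite[Th.~3.3]{KoMo}. The associated contraction is $\hat Y_\lambda\ra Y_\lambda$, so $Y_\lambda$ is projective. Adding a small multiple of $i\partial\bar\partial$ of a cut-off of $\vert z\vert^2$ in the orbifold chart at $p$ to the Fubini--Study form gives an orbifold K\"ahler form. Clearly $c_1(Y_\lambda)=0$.

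By Yau's theorem for orbifolds \cite[Th.~3.3]{Joy2}, $Y_\lambda$ has a Ricci-flat K\"ahler metric, and by Bochner's formula all its holomorphic forms are parallel. Since $\alpha$ acts on $(k,0)$-forms at $p$ by $i^k$, there are none of degree 1, 2 or 3. In particular $h^{2,0}(Y_\lambda)=0$. By Hartogs' theorem there are none on $\hat Y_\lambda$ either, so $\chi(\mathcal O_{\hat Y_\lambda})=2$.

Any connected finite unramified cover of $\hat Y_\lambda$ contains a copy of a neighbourhood of $E$. So the same argument gives $\chi(\mathcal O)=2$ for the cover, and its degree must be 1. But $\pi_1(\hat Y_\lambda)$ is virtually abelian by the Cheeger--Gromoll theorem, and so residually finite. Hence it is trivial.

Therefore $\pi_1(\hat Y_\lambda\setminus E)$ is normally generated by a small loop around $E$. For $z\in C$, the fibre of $P$ over $(z,o)$ is a rational curve in $W_\lambda$ which meets $E_o$ transversely in one point and misses $E_{\tau o}$. It induces a map $\CP^1\ra\hat Y_\lambda$ meeting $E$ once, transversely. So the loop is contractible, and $Y_\lambda\setminus\{p\}$ is simply-connected.
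\end{proof}

\section{The symmetries of $Y_\lambda$}
\label{s6}

In this section we fix $\lambda\in\R\setminus\Delta$, drop it from the notation, and verify Condition \ref{cond2}. The involution $\gamma$ commutes with $\sigma$, preserves the holomorphic volume form, and acts on $E$ as $\iota$. So part (i) holds.

For $s\in\{\pm4,\pm4i\}$ let $K_s\subset\CP^3$ be the quartic surface $q=(\lambda+\epsilon s)Q^2$. It is smooth, by Lemma \ref{quartic}(i) and because $\lambda+\epsilon s$ is not a critical value of $f$. Let $T$ be the union of $R$ and the four surfaces $K_s$. The fibre of $\tilde W$ over $z\in\CP^3$ is a smooth curve of genus one if and only if $z\notin T$.

\begin{prop}
\label{hodge}
The involution $\gamma$ acts trivially on $H^2(\hat Y)$ and $H^{3,1}(\hat Y)$.
\end{prop}

\begin{proof}
Let $V\subset\tilde W$ be the part over $\CP^3\setminus T$. It is a bundle of genus one curves on which $\tau$ acts by translations. By the Leray spectral sequence $\tau$ acts unipotently on $H^*(V)$, and so trivially, as it has finite order. Hence any class $\xi\in H^k(\tilde W,\C)$ with $\tau^*\xi=-\xi$ restricts to zero on $V$.

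Let $T_1,\ldots,T_n$ be resolutions of the irreducible components of the divisor $\tilde W\setminus V$. By Deligne \cite[Cor.~8.2.8]{Del}, the kernel of $H^k(\tilde W,\C)\ra H^k(V,\C)$ is the image of the Gysin map from $\bigoplus_jH^{k-2}(T_j,\C)$, which is a morphism of Hodge structures of type $(1,1)$. So if $\xi$ lies in $H^2$ or $H^{3,1}$, then it comes from $\bigoplus_jH^0(T_j)$ or $\bigoplus_jH^{2,0}(T_j)$ respectively.

We claim that $\iota$ preserves each component, so that we can take the $T_j$ to be $\iota$-equivariant, and that it acts trivially on these spaces. For components over $R$ this is Proposition \ref{resolve}(iii). A component over $K_s$ is birational to the product of $K_s$ with a component of $B_s$, which is a rational curve, and $\iota$ acts on the first factor alone. It acts trivially on $H^{2,0}(K_s)$, since it has determinant 1 and preserves the equation of $K_s$. This proves the claim.

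Thus on $H^2(\tilde W)$ and $H^{3,1}(\tilde W)$ every $\tau$-odd class is $\iota$-invariant, and so $\delta$-odd. It follows that $\tau$, and hence $\iota$, acts trivially on the $\delta$-invariant parts. Finally, if $\Sigma$ is the fixed set of $\delta$ then
\[
H^k(\hat Y,\C)=H^k(\tilde W,\C)^\delta\oplus H^{k-2}(\Sigma,\C),
\]
with Hodge types in the second summand shifted by $(1,1)$. By Proposition \ref{resolve}(iv), $\iota$ acts trivially on $H^0(\Sigma)$, and $H^{2,0}(\Sigma)=0$.
\end{proof}

\begin{prop}
\label{aut}
There is a K\"ahler class $\kappa$ on $Y$, with $\sigma^*\kappa=-\kappa$, for which Condition \ref{cond2} holds.
\end{prop}

\begin{proof}
Let $H^-$ be the $(-1)$-eigenspace of $\sigma$ on $H^2(Y)$. It is defined over $\Q$, and as $h^{2,0}(Y)=0$ the K\"ahler classes form a nonempty open subset of it. Choose $\kappa$ lying in no proper rational subspace of $H^-$. By Proposition \ref{hodge}, $\gamma$ preserves $\kappa$ and part (ii) holds. It remains to prove (iii).

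Let $\varphi$ be a holomorphic automorphism of $Y$ commuting with $\sigma$ and preserving $\kappa$ and $\theta$. By the choice of $\kappa$ it acts trivially on $H^-$. It lifts to $\hat Y$, preserving $E$. So it acts trivially on $H^-\oplus\R[E]$, which is the $(-1)$-eigenspace of $\sigma$ on $H^2(\hat Y)$.

The projection $\varpi:\hat Y\ra\CP^3/\an\iota$ has connected fibres, and $\sigma$ covers an antiholomorphic map of the base, which has $b^2=1$. So the pull-back of an ample class lies in this eigenspace. Thus $\varphi$ preserves the set of curves contracted by $\varpi$, and permutes the fibres.

Let $A$ be the restriction of $\varphi$ to $E\cong\CP^3$. For $z\in E\setminus(\ell_1\cup\ell_2)$, the fibre of $\varpi$ through $z$ is isomorphic to the fibre of $\tilde W$ over $z$. So $A$ preserves the surface $T$. It therefore preserves the quadric $R$ and permutes the quartics $K_s$, which span the same pencil as $q$ and $Q^2$. Hence $f\circ A$ is an affine function of $f$, and $A$ is $1$ or $\iota$ by Lemma \ref{quartic}(iii).

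Composing with $\gamma$ if necessary, suppose $A=1$. Then the derivative of $\varphi$ at $p$ is a scalar. It preserves $\theta$, so it lies in $\an\alpha$. But $\varphi$ is an isometry of the Ricci-flat metric in $\kappa$, so $\varphi=1$.
\end{proof}

\section{Proof of the main theorem}
\label{s7}

The real points of $\Delta$ are the 40 distinct numbers $c_k\pm4\epsilon$, which we call {\it walls}. Let $\lambda_*=c_k\pm4\epsilon$ be one of them. Then $\Phi$ has exactly four critical points with value $\lambda_*$, of the form
\begin{equation}
\label{four}
(z,n),\quad(\iota z,n),\quad(z,\tau n),\quad(\iota z,\tau n),
\end{equation}
where $f(z)=c_k$ and $e(n)=\mp4$. Each is fixed by $\rho$, while the group $\an{\delta,\sigma}$ permutes them simply transitively. We use the second of these facts first.

\begin{prop}
\label{diffeo}
The pairs $(Y_\lambda,\sigma)$ for $\lambda\in\R\setminus\Delta$ are all diffeomorphic as orbifolds with involution.
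\end{prop}

\begin{proof}
Between walls they form a smooth proper family of orbifolds with involution. Such a family is locally trivial, by the usual proof of Ehresmann's theorem with invariant lifts of vector fields. So it is enough to pass a wall $\lambda_*$.

Choose a small closed ball in $U$ about one of the points \eqref{four}, containing no other critical point of $\Phi$, whose four translates under $\an{\delta,\sigma}$ are disjoint. Let $\psi_0$ be a smooth real function supported in its interior and equal to 1 near its centre. For $\nu\in\R$ put
\[
\psi=\psi_0+\psi_0\circ\delta-\psi_0\circ\sigma-\psi_0\circ\delta\sigma,\qquad \Phi_\nu=\Phi+i\nu\psi.
\]
Then $\Phi_\nu\circ\delta=\Phi_\nu$ and $\Phi_\nu\circ\sigma=\overline{\Phi_\nu}$, so for real $\lambda$ the set $\{\Phi_\nu=\lambda\}$ is preserved by $\delta$ and $\sigma$.

If $\nu$ is small then $\Phi_\nu$, as a smooth map to $\R^2$, is a submersion on the four balls except at their centres. Its values at the centres are $\lambda_*\pm i\nu$. So $\{\Phi_\nu=\lambda\}$ is a regular level set for all $(\lambda,\nu)$ in a small punctured disc about $(\lambda_*,0)$ in $\R^2$.

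Replace the open subset $\{\Phi=\lambda\}$ of $\tilde W_\lambda$ by $\{\Phi_\nu=\lambda\}$, which agrees with it outside the support of $\psi$. This gives a smooth proper family of manifolds with an action of $\an{\delta,\sigma}$ over the punctured disc. The fixed set of $\delta$ and the divisors $E_o,E_{\tau o}$ lie outside the balls. So we can blow up, divide by $\delta$ and contract as before. The result is a smooth proper family of orbifolds with involution, whose fibre at $(\lambda,0)$ is $(Y_\lambda,\sigma)$. As the punctured disc is connected, the proposition follows.
\end{proof}

The perturbation $\Phi_\nu$ is not $\gamma$-invariant. The next result shows that this is unavoidable.

\begin{prop}
\label{jump}
The number $L(\gamma,\hat Y_\lambda)$ is independent of $\lambda\in\R\setminus\Delta$. The number $L(\gamma\sigma,\hat Y_\lambda)$ is constant between walls, and increases by $4$ as $\lambda$ increases through each wall $c_k\pm4\epsilon$ with $5\le k\le12$.
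\end{prop}

\begin{proof}
The pairs $(\hat Y_\lambda,\gamma)$ form a smooth proper family over the connected set $\C\setminus\Delta$, which gives the first statement.

As $\gamma\sigma=\rho$ is a smooth involution, its Lefschetz number is the Euler characteristic of its fixed set. Let $N_\lambda$ be the fixed set of $\rho$ in $\tilde W_\lambda$. It is a compact 4-manifold lying over $\RP^3$, and $\delta$ acts freely on it. The involution $\delta\rho$ has no fixed points, since it acts on $\CP^3$ by $z\mapsto\iota\bar z$. So the fixed set of $\rho$ in $\hat Y_\lambda$ is $N_\lambda/\an\delta$, and
\[
L(\gamma\sigma,\hat Y_\lambda)=\ha\chi(N_\lambda).
\]

The union of the $N_\lambda$ over all real $\lambda$ is a smooth 5-manifold, on which $\lambda$ is a proper function. Over $U$ this manifold is the fixed set of $\rho$ in $U$ and the function is $\Phi$, and there are no critical points elsewhere. So it is a Morse function. At a wall with $5\le k\le12$ it has the four critical points \eqref{four}. Each has index 2, since $f$ and $-\epsilon e$ both have index 1. Passing such a point replaces $S^1\times D^3$ by $D^2\times S^2$ in the level set, which adds 2 to its Euler characteristic. So $\chi(N_\lambda)$ increases by 8.
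\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The 16 walls $c_k\pm4\epsilon$ with $5\le k\le12$ are consecutive. Choose $\lambda_0<\cdots<\lambda_{16}$ in $\R\setminus\Delta$ such that each interval $(\lambda_{j-1},\lambda_j)$ contains one of them and no other wall.

By Propositions \ref{Ycond} and \ref{aut}, Theorem \ref{compute} applies to each $Y_{\lambda_j}$, with either sign of $\theta$. By Proposition \ref{diffeo} and Lemma \ref{smoothtype} we can choose the signs so that the 17 resulting manifolds are all diffeomorphic to one compact, simply-connected manifold $M$. We obtain torsion-free $\Spin(7)$-structures $\Omega_{(0)},\ldots,\Omega_{(16)}$ on $M$ with holonomy $\Spin(7)$. By Theorem \ref{compute} and Proposition \ref{jump}, there is an integer $l$ such that
\[
\Lambda(\Omega_{(j)})=\{\chi(M),\ l+2j\}\qquad\text{for }j=0,\ldots,16.
\]
These sets are distinct. So by Theorem \ref{invariant} the $\Omega_{(j)}$ lie in different connected components of $\mathcal X/\Diff(M)$.
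\end{proof}

\begin{cor}
\label{cor}
On this manifold $M$, the moduli spaces of Ricci-flat metrics and of metrics with nonnegative scalar curvature each have at least $17$ connected components. Also, there are nine torsion-free $\Spin(7)$-structures on $M$ which are homotopic as $\Spin(7)$-structures, but lie in different components of $\mathcal X/\Diff(M)$.
\end{cor}

\begin{proof}
Since $\hat A(M)=1$, the Lichnerowicz formula shows that any metric on $M$ with nonnegative scalar curvature has a parallel positive spinor. It therefore comes from a point of $\mathcal X$, and both moduli spaces equal $\mathcal X/\Diff(M)$.

As $M$ is simply-connected, a $\Spin(7)$-structure compatible with the orientation is given by a metric and a unit positive spinor. Since $H^7(M,\Z)=0$ and $H^8(M,\pi_8(S^7))=\Z_2$, obstruction theory shows that there are at most two homotopy classes; see also \cite{Alv}. One of them contains at least nine of the $\Omega_{(j)}$.
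\end{proof}

\section{Conclusions}
\label{s8}

A compact manifold with holonomy $\Spin(7)$ is not determined up to deformation by its diffeomorphism type, even together with the homotopy class of its $\Spin(7)$-structure. Examples have usually been told apart by their Betti numbers, but any count based on the topology of the underlying manifold will miss some deformation classes.

The reason is that the construction of \cite{Joy2} uses real algebraic geometry. The Calabi--Yau 4-folds $\hat Y_\lambda$ all lie in one complex family, since a complex parameter can go around the points of $\Delta$. The involution $\sigma$ confines $\lambda$ to the real line, which $\Delta$ disconnects. One might hope to get around the walls using metrics with full holonomy, far from any Calabi--Yau orbifold. Theorem \ref{invariant} shows that this is impossible.

We do not know the exact number of components for our manifold, or whether the number of components is finite for every compact 8-manifold. Our invariant also says nothing about components whose general metric has no isometries. It would be interesting to find an invariant which separates those.

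\end{document}
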